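\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\dv}{\operatorname{div}}

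\begin{document}
\title[Uniqueness of the inviscid limit]{Uniqueness of the inviscid limit for Boussinesq system forced by additive noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Regular additive noise does not give uniqueness in law for weak solutions of the Boussinesq system. We prove that a rough additive noise selects one solution, even in the absence of all dissipation. We construct a fixed Wiener process, of arbitrarily small trace in $H^{-2}(\T^n)$, such that almost surely and for all initial data in $H^s$, $s>\frac n2-1$, the solutions converge as viscosity and diffusivity vanish. The limit does not depend on their relative size, is continuous in the data, and solves the inviscid system. It is global in time for $n=2$ and local for $n=3$. The Euler equations are a special case. Every non-zero initial temperature is dissipated anomalously. The large scales acquire an eddy viscosity and an eddy diffusivity whose ratio, for $n=3$, is the number $0.7179\ldots$ predicted by renormalization group theory.
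\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation from physics and applications}
Molecular viscosity and diffusivity are tiny in the atmosphere and the ocean. Yet if they are set to zero, the equations of motion lose their predictive power: a vortex sheet, or heavy fluid resting on light fluid, can be continued in infinitely many ways. In practice one uses eddy coefficients, which represent the action of small scales on large ones.

The renormalization group theory of randomly stirred fluids \cite{FNS77,DM79,FSP82,YO86} makes this quantitative for an additive force that is white in time. One removes a shell of high frequencies, replaces it by increments of viscosity and diffusivity, and repeats. This formal procedure predicts that under a sufficiently rough force the large scales forget the molecular coefficients, and that the ratio of the eddy coefficients is universal. It thus suggests that additive noise can single out one solution of the inviscid equations. We prove that this is so for a hierarchical noise.

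\subsection{Previous results concerning uniqueness}
On $\T^n=(\R/2\pi\mathbb Z)^n$, $n\in\{2,3\}$, we consider
\begin{subequations}\label{B}
\begin{align}
&du+[\gamma(-\Delta)^m u-\nu\Delta u+\dv(u\otimes u)+\nabla\pi-\theta e^n]\,dt=dB_1,\qquad \nabla\cdot u=0,\\
&d\theta+[-\kappa\Delta\theta+\dv(u\theta)]\,dt=dB_2,
\end{align}
\end{subequations}
where $\gamma\in\{0,1\}$, $m\in(0,1)$ and $\nu,\kappa\in[0,1]$. For $\gamma=\nu=\kappa=0$ this is the inviscid Boussinesq system. It reduces to the Euler equations if $\theta$ and $B_2$ vanish.

Hofmanov\'a, Zhu and Zhu \cite{HZZ} proved non-uniqueness in law for weak solutions of the stochastic Navier--Stokes equations. Yamazaki \cite{Y21} did so for the Boussinesq system with spatially regular noise; his two-dimensional system is \eqref{B} with $\gamma=\kappa=1$ and $\nu=0$. Without noise, the flat vortex sheet \cite{S11} and the Rayleigh--Taylor interface \cite{GK22} have infinitely many inviscid evolutions that satisfy an energy inequality. Non-uniqueness has also been obtained for Leray--Hopf solutions \cite{ABC22,HWY25} and for the planar Euler equations with unbounded vorticity \cite{C26,HQSZ26}. These results make the selection of a solution a central question. The natural candidate is the limit of vanishing dissipation, but for rough data compactness provides only subsequential limits, which need not be weak solutions.

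Most positive results concern transport noise. Such noise restores uniqueness for the linear transport equation \cite{FGP10} and for the planar Euler equations with $L^p$ vorticity \cite{CM23}. It produces an eddy viscosity in a scaling limit \cite{G20,L20}, and it prevents blow-up for the Navier--Stokes equations with high probability \cite{FL21,A26}. For additive noise, Markov selections with the strong Feller property exist \cite{DD03,FR08}, and transport noise has been derived from additive noise in systems with a postulated separation of scales \cite{FP22,DP24}. Chen \cite{Ch26} regularizes the Navier--Stokes equations at fixed viscosity by an additive-type noise whose random coefficients are built from the initial datum. We know of no earlier result in which a fixed additive noise makes the inviscid limit converge for all data in a class where the Euler equations have non-unique solutions.

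\section{Statement of main results}
The torus carries its normalized measure. All unknowns are real and mean-zero, and we write $U=(u,\theta)$. Let $\cW^\beta$ be the space with norm
\[
\|F\|_\beta=\sum_{k\in\mathbb Z^n}\max\{1,|k|\}^\beta|\hat F(k)|,
\]
and let $P_N$ be the projection onto the frequencies $|k|\le N$. We fix $\gamma$, $m$, a Wiener process $B_2$ with finitely many Fourier modes (possibly zero), and exponents
\begin{equation}\label{sp}
\tfrac n2-1<s<1,\qquad p>2,\qquad \tfrac 2p>\tfrac n2-s .
\end{equation}
Convergence will take place in the space $Y_T$ with norm
\[
\|U\|_{Y_T}=\|u\|_{L^p(0,T;\cW^{-2})}+\|\theta\|_{L^p(0,T;\cW^0)}.
\]

The noise has the form
\begin{equation}\label{noise}
B_1(t,x)=\sum_{j\ge1}g_j\lambda_j^2\sin(\lambda_j\xi_j\cdot x)\,W_j(t).
\end{equation}
Here $g_j>0$, the integers $\lambda_j$ satisfy $\lambda_{j+1}>2\lambda_j$, and $\xi_j$ belongs to the set $\mathbb D$ of the $n^2$ vectors $e^i$ and $e^i\pm e^{i'}$, $i<i'$. The $W_j$ are independent standard Brownian motions in $\xi_j^\perp\subset\R^n$. We set
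\begin{equation}\label{trace}
h_j=\frac{(n-1)g_j^2}{2|\xi_j|^4},\qquad \cT=\sum_{j\ge1}h_j=\E\|\Delta^{-1}B_1(1)\|_{L^2}^2,\qquad \fs_J=\sum_{j>J}h_j .
\end{equation}
Thus $\cT$ is the trace of the covariance of $B_1$ in $\dot H^{-2}$.

We call $(\nu,\kappa,J)$ \emph{admissible} if $\fs_J\le\nu,\kappa\le1$. In that case $U^{\nu,\kappa,J}$ denotes the strong solution of \eqref{B} in which $B_1$ is replaced by the first $J$ terms of \eqref{noise}, that is, by a Fourier truncation.

\begin{theorem}\label{T1}
Let $n=2$ and $\cT>0$. There exist a noise \eqref{noise} with trace $\cT$ and integers $N_j\to\infty$ such that the following holds almost surely. For every $U^\ini\in H^s$ and every $(\nu,\kappa)\in[0,1]^2$ there is $U^{\nu,\kappa}$ such that, for all $T>0$:
\begin{enumerate}
\item[(i)] If $(\nu_i,\kappa_i,J_i)\to(\nu,\kappa,\infty)$ are admissible and $U_i^\ini\rightharpoonup U^\ini$ in $H^s$, then the solutions $U^{\nu_i,\kappa_i,J_i}$ starting from $U_i^\ini$ converge to $U^{\nu,\kappa}$ in $Y_T$.
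\item[(ii)] The map $(\nu,\kappa,U^\ini)\mapsto U^{\nu,\kappa}$ is continuous from $[0,1]^2\times H^s$ to $Y_T$. In particular, $U^{\nu,\kappa}\to U^{0,0}$ as $(\nu,\kappa)\to(0,0)$.
\item[(iii)] $U^{\nu,\kappa}$ solves the time-integrated form of \eqref{B}, with datum $U^\ini$, in the sense of distributions. The Leray-projected nonlinear terms are understood as the limits of the same expressions evaluated at $P_{N_j}U^{\nu,\kappa}$. These limits exist, and no counterterm is subtracted.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T2}
Let $n=3$ and $\cT>0$. There exist a noise \eqref{noise} with trace $\cT$ and integers $N_j\to\infty$ such that the following holds almost surely. For every $R>0$ there are $T>0$ and $J_0$ such that $U^{\nu,\kappa,J}$ exists on $[0,T]$ for all admissible triples with $J\ge J_0$ and all $\|U^\ini\|_{H^s}\le R$. Statements (i)--(iii) of Theorem \ref{T1} hold on $[0,T]$ for data in this ball.
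\end{theorem}

\begin{theorem}\label{T3}
Let $B_2=0$ and let $B_1$ be the noise constructed for Theorem \ref{T1} or \ref{T2}. Almost surely, for every datum with $\theta^\ini\ne0$, every $T>0$ covered by that theorem, and all admissible $(\nu_i,\kappa_i,J_i)\to(\nu,0,\infty)$,
\[
\liminf_{i\to\infty}\ \kappa_i\int_0^T\|\nabla\theta^{\nu_i,\kappa_i,J_i}\|_{L^2}^2\,dt>0 .
\]
\end{theorem}

To describe the large scales, we define $\Phi_t(\nu,\kappa)=(\nu(t),\kappa(t))$ by
\begin{equation}\label{flow}
\nu(t)^3=\nu^3+\frac{3t}{4(n+2)},\qquad \kappa(t)=\kappa+\int_0^t\frac{dt'}{2n\,\nu(t')\,(\nu(t')+\kappa(t'))}.
\end{equation}
The integrand is $O(t'^{-2/3})$ and decreases in $\kappa(t')$. Hence the solution exists and is unique even if $\nu=0$, and $\Phi$ is continuous on $[0,\infty)\times[0,1]^2$.

\begin{theorem}\label{T4}
Let $B_2=0$ and $R,T,\cT,\eta>0$. If $n=3$, assume that $\cT$ is sufficiently large in terms of $R$ and $T$. Then the noise of Theorem \ref{T1} or \ref{T2} can be chosen so that, with probability at least $1-\eta$, the following holds for all $(\nu,\kappa)\in[0,1]^2$ and all $\|U^\ini\|_{H^s}\le R$. The solution $U^{\nu,\kappa}$ exists on $[0,T]$ and
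\[
\|U^{\nu,\kappa}-\bar U\|_{Y_T}\le\eta,
\]
where $\bar U$ solves the unforced system \eqref{B} with the same datum and with viscosity and diffusivity $(\nu_*,\kappa_*)=\Phi_\cT(\nu,\kappa)$. For $\nu=\kappa=0$,
\begin{equation}\label{Pr}
\nu_*=\Big(\frac{3\cT}{4(n+2)}\Big)^{1/3},\qquad \frac{\kappa_*}{\nu_*}\Big(1+\frac{\kappa_*}{\nu_*}\Big)=\frac{2(n+2)}{n}.
\end{equation}
\end{theorem}

\begin{remark}
The noise and the exceptional null set are independent of the datum and of $(\nu,\kappa)$. For $n=2$ the limit is a non-anticipating function of the noise, so all admissible approximations have the same limit in law. For small $s$ the data include flat vortex sheets, Rayleigh--Taylor interfaces and velocities with vorticity in a given $L^q$, $q>1$. The case $\gamma=\kappa=1$, $\nu=0$ gives a canonical solution of the planar system of \cite{Y21} driven by \eqref{noise}. For $n=3$, \eqref{Pr} gives $\nu_*/\kappa_*=0.7179\ldots$, the turbulent Prandtl number of \cite{YO86}.
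\end{remark}

\begin{remark}
What is unique is the limit of the approximations. We do not claim uniqueness among all distributional solutions. The truncation must be removed fast enough that $\fs_J\le\nu,\kappa$, and for $n=3$ the almost sure statement is local in time. The noise is lacunary and not of trace class in $L^2$, so the limiting velocity is a distribution. It is nevertheless smoother than the Landau--Lifshitz thermal noise, which has infinite trace in $H^{-2}$.
\end{remark}

\begin{remark}
We homogenize the nonlinear system once for each term of \eqref{noise}. The formal scheme is that of \cite{FNS77,YO86}. Eddy viscosities of parallel flows, including their negative directions, go back to \cite{MS61,DF91}. Rigorous iterated homogenization with alternating shears was developed for passive scalars in a prescribed flow \cite{AV25,BSW26}, and we borrow this idea. Here the shears are part of the unknown, and two further difficulties arise. First, their amplitudes are Gaussian, so they make infinitely many large excursions in the limit. We control these by a parity structure of the linearized operator (Lemma \ref{Llin}). Second, homogenization could alter the nonlinear term. It does not, because the noise is white in time; see \eqref{cancel}.
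\end{remark}

\section{Notations and preliminaries}
We identify $k\in\R^n$ with $(k,0)\in\R^{n+1}$, so that $U$ is a divergence-free $\R^{n+1}$-valued field on $\T^n$. Let $\Pi_k$ be the orthogonal projection of $\mathbb C^{n+1}$ onto $k^\perp$, with $\Pi_0=0$, and let $\mathbb P$ be the corresponding multiplier. Let $\Pi_k^u$ be $\Pi_k$ followed by deletion of the last component. We write $P_{>N}=\mathrm{Id}-P_N$, and $\cP_N$ for the mean-zero, divergence-free trigonometric polynomials of degree at most $N$. We set
\[
\cN(U,V)=\mathbb P((U\cdot\nabla)V),\qquad \cN_s(U,V)=\cN(U,V)+\cN(V,U),\qquad \cB U=\mathbb P(\theta e^n).
\]
For divergence-free $U$ we have
\begin{equation}\label{alg}
\|\cN(U,V)\|_{-1}\le\|U\|_0\|V\|_0,\qquad \|\cB U\|_{-1}\le\|U\|_0 .
\end{equation}
We work in $X_T=L^p(0,T;\cW^0)$. By \eqref{sp} we can fix $\alpha$ and $p_*$ with
\begin{equation}\label{exps}
\frac n2-s<\alpha<\frac2p,\qquad \frac3{p_*}<\frac12-\frac1p,\qquad \frac1{p_*}<\frac1p-\frac\alpha2 .
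\end{equation}
Then $H^s\subset\cW^{-\alpha}$ and $\|P_{>N}F\|_{-\alpha}\le CN^{-c}\|F\|_{H^s}$ for some $c>0$.

Homogenization forces us to allow anisotropic dissipation. Let $\cQ$ be the finite-dimensional space of symbols $\sA(k)=\Pi_kA(k)\Pi_k$, where $A(k)$ is a real matrix of quadratic forms in $k$, block-diagonal with respect to velocity and temperature. Its norm is $|\sA|=\sup_{|k|=1}|\sA(k)|$. For $\mu\in(0,1]$, let $\cQ_\mu$ be the compact convex set of those $\sA$ with
\[
|\sA|\le\mu^{-1},\qquad \operatorname{Re}\,\bar b\cdot\sA(k)b\ge\mu|k|^2|b|^2\quad\text{for all }b\perp k.
\]
The isotropic symbol $\sI(\nu,\kappa)$ corresponds to $A(k)=|k|^2\operatorname{diag}(\nu,\dots,\nu,\kappa)$. Let $\Lambda_\sA$ be the multiplier with symbol $\sA(k)+\gamma|k|^{2m}\Pi^u_k$.

Given a continuous path $Z$ in some $\cP_N$ with $Z(0)=0$, a \emph{solution with data} $(\sA,U^\ini,Z)$ is an element $U\in X_T$ whose Fourier coefficients satisfy
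\begin{equation}\label{eff}
U(t)=U^\ini+Z(t)+\int_0^t[-\Lambda_\sA U-\cN(U,U)+\cB U]\,dt'.
\end{equation}

Let $R,T_*\ge1$ and let $\cZ$ be a compact set of such paths in $C([0,T_*];\cP_{N_0})$. We denote by $\mathcal D$ the product of $\cQ_\mu$, the closed ball of radius $R$ in $H^s$ with its weak topology, and $\cZ$. We denote by $\cS(\mu,R,T_*,\cZ)$ the set of solutions with data in $\mathcal D$, defined on some $[0,T]$ with $T\le T_*$, such that $\|U\|_{X_T}\le R$. The following standard facts are proved in Subsection \ref{Sbasic}.

\begin{lemma}\label{Lbasic}
\begin{enumerate}
\item[(a)] Solutions are unique and belong to $C_tH^s\cap L^2_tH^{s+1}$.
\item[(b)] If $n=2$, all data in $\mathcal D$ have solutions on $[0,T_*]$, bounded in $X_{T_*}$. If $n=3$, there is $T>0$ such that they all have solutions with $\|U\|_{X_T}\le1$.
\item[(c)] Uniformly over $U\in\cS(\mu,R,T_*,\cZ)$ we have $\|P_{>N}U\|_{X_T}\le CN^{-c}$ for $N\ge N_0$. For each $N$, the functions $P_NU$ are bounded and equicontinuous in time.
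\item[(d)] If solutions in $\cS(\mu,R,T_*,\cZ)$ are defined on a common $[0,T]$ and their data converge in $\mathcal D$, then they converge in $X_T$ to the solution with the limiting data.
\end{enumerate}
\end{lemma}

Finally we define the eddy symbol. For $\xi\in\mathbb D$ let $\mathbb V_\xi=\xi^\perp\cap\R^n$, which is invariant under $\sA(\xi)$. Let $\mathfrak a$ be the stationary solution in $\mathbb V_\xi$ of $d\mathfrak a=-\sA(\xi)\mathfrak a\,d\tau+dW$, where $W$ is a standard Brownian motion. With $H(a,\zeta)b=(a\cdot\zeta)b+(\zeta\cdot b)a$, we put
\begin{equation}\label{eddy}
\sE_\xi[\sA](k)=\frac12\,\Pi_k\int_0^\infty\E\Big[H(\mathfrak a(\sigma),k)\,(k\cdot\nabla_\zeta)\big(e^{-\sigma\sA(\zeta)}\Pi_\zeta H(\mathfrak a(0),\zeta)\big)\Big|_{\zeta=\xi}\Big]d\sigma\;\Pi_k .
\end{equation}
The integrand is block-diagonal and quadratic in $k$. It decays exponentially in $\sigma$, together with its derivatives in $\sA$. Hence $\sE_\xi$ is a smooth map from each $\cQ_\mu$ into $\cQ$.

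\section{Proofs of Theorems \ref{T1}--\ref{T4}}
The proofs rest on two propositions. The first replaces one term of the noise by an increment of the dissipation.

\begin{proposition}\label{Pstep}
For every $\mu\in(0,1]$ there is $g_0(\mu)\in(0,1]$ with the following property. Fix $\xi\in\mathbb D$, $0<g\le g_0(\mu)$, $\eta\in(0,1)$, and $R,T_*,\cZ$ as above. Let $W$ be a standard Brownian motion in $\mathbb V_\xi$, and put
\[
Z^\lambda=g\lambda^2\sin(\lambda\xi\cdot x)W(t).
\]
For every sufficiently large $\lambda\in\mathbb N$ there are $R'<\infty$ and an event of probability at least $1-\eta$ on which the following holds.

Whenever $\sA\in\cQ_\mu$ and $U'\in\cS(\mu,R,T_*,\cZ)$ is a solution on $[0,T]$ with data $(\sA+g^2\sE_\xi[\sA],U^\ini,Z)$, there is a solution $U$ on $[0,T]$ with data $(\sA,U^\ini,Z+Z^\lambda)$, and
\[
\|U\|_{X_T}\le R',\qquad \|U-U'\|_{Y_T}\le\eta .
\]
\end{proposition}

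The second controls the infinite composition of these increments. It is proved in Subsection \ref{SRG}.

\begin{proposition}\label{PRG}
Given $\cT,\delta>0$, there are $\xi_j\in\mathbb D$, a non-increasing sequence $\mu_j\in(0,1]$, and $0<g_j\le g_0(\mu_j)$ with $\sum_jh_j=\cT$, such that the following holds. For admissible $(\nu,\kappa,J)$ define $\sA_j=\sA_j^{\nu,\kappa,J}$ by
\begin{equation}\label{rec}
\sA_J=\sI(\nu,\kappa),\qquad \sA_{j-1}=\sA_j+g_j^2\sE_{\xi_j}[\sA_j],\qquad j=J,\dots,1 .
\end{equation}
\begin{enumerate}
\item[(a)] Both $\sA_j$ and $\sA_{j-1}$ lie in $\cQ_{\mu_j}$, and $|\sA_0-\sI(\Phi_{\cT-\fs_J}(\nu,\kappa))|\le\delta$.
\item[(b)] For each $j$, the symbols $\sA_j^{\nu',\kappa',J}$ converge to a limit $\sA_j^{\nu,\kappa}$ as $(\nu',\kappa',J)\to(\nu,\kappa,\infty)$ through admissible triples.
\item[(c)] $\sA_j^{\nu,\kappa}\to\sI(\nu,\kappa)$ as $j\to\infty$.
\end{enumerate}
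\end{proposition}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2} assuming Propositions \ref{Pstep} and \ref{PRG}]
\emph{Choice of the frequencies.} Fix $\delta>0$, $R_0,T_0\ge1$ and $\eta_0\in(0,1)$; their values matter only for Theorem \ref{T4}. Take $\xi_j,g_j,\mu_j$ from Proposition \ref{PRG}. Let $Z_j$ be the pair formed by the first $j$ terms of \eqref{noise} and by $B_2$. Put $T_j=T_0+j$, $R_0'=0$ and $\lambda_0=1$. Once $\lambda_1,\dots,\lambda_{j-1}$ are fixed, we choose in this order:
\begin{itemize}
\item a compact set $\cZ_j$ of paths on $[0,T_j]$ with $\Pb(Z_{j-1}\notin\cZ_j)\le2^{-j-1}\eta_0$;
\item $R_j\ge\max\{R_{j-1}+1,R'_{j-1}\}$, which for $n=2$ also exceeds the bound of Lemma \ref{Lbasic}(b) for the parameters $(\mu_j,R_0+j,T_j,\cZ_j)$;
\item an integer $N_j\ge j$ such that $\|P_{>N_j}U\|_{X_T}\le2^{-j}/R_j$ on $\cS_j=\cS(\mu_j,R_j,T_j,\cZ_j)$;
\item $\eta_j=\min\{\eta_{j-1}/4,\ 2^{-j}\mu_j/(R_jN_j^2)\}$;
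\item $\lambda_j>2\lambda_{j-1}$, a bound $R_j'$ and an event $\Omega_j$, given by Proposition \ref{Pstep} for $(\mu_j,\xi_j,g_j,\eta_j,R_j,T_j,\cZ_j)$ and $W=W_j$.
\end{itemize}
The events $E_j=\Omega_j\cap\{Z_{j-1}\in\cZ_j\}$ satisfy $\sum_j\Pb(E_j^c)<\eta_0$. Almost surely, therefore, $E_j$ holds for all large $j$. We fix such a realization.

\emph{Climbing through the scales.} For an admissible triple and $j\le J$, let $U_j$ be the solution with data $(\sA_j^{\nu,\kappa,J},U^\ini,Z_j)$. Thus $U_J=U^{\nu,\kappa,J}$. Given $R$, and also $T$ if $n=2$, take $j_0$ so large that $E_j$ holds for $j\ge j_0$, $R\le R_0+j_0$ and, if $n=2$, $T\le T_{j_0}$. Then, for all $\|U^\ini\|_{H^s}\le R$ and all admissible triples with $J\ge j_0$,
\begin{equation}\label{start}
U_{j_0-1}\text{ exists on }[0,T]\text{ and belongs to }\cS_{j_0}.
\end{equation}
For $n=2$ this follows from the choice of $R_{j_0}$. For $n=3$ it follows from Lemma \ref{Lbasic}(b), which determines $T$.

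By \eqref{rec} and Proposition \ref{Pstep}, if $U_{j-1}\in\cS_j$ then $U_j$ exists on $[0,T]$, with $\|U_j\|_{X_T}\le R_{j+1}$ and $\|U_j-U_{j-1}\|_{Y_T}\le\eta_j$. By induction $U^{\nu,\kappa,J}$ exists on $[0,T]$, and
\begin{equation}\label{tele}
U_{j-1}\in\cS_j,\qquad\|U^{\nu,\kappa,J}-U_{j-1}\|_{Y_T}\le2\eta_j\qquad(j_0\le j\le J).
\end{equation}

\emph{Passage to the limit.} Consider a sequence as in (i), and fix $j\ge j_0$. By Proposition \ref{PRG}(b) and Lemma \ref{Lbasic}(d), the corresponding $U_{j-1}$ converge in $X_T$ to the solution $U_{j-1}^{\nu,\kappa}\in\cS_j$ with data $(\sA_{j-1}^{\nu,\kappa},U^\ini,Z_{j-1})$. Since $\eta_j\to0$, \eqref{tele} shows that $U^{\nu_i,\kappa_i,J_i}$ is Cauchy in $Y_T$. Its limit $U^{\nu,\kappa}$ satisfies
\begin{equation}\label{close}
\|U^{\nu,\kappa}-U^{\nu,\kappa}_{j-1}\|_{Y_T}\le2\eta_j\qquad(j\ge j_0).
\end{equation}
Hence it does not depend on the sequence. This proves (i), and (ii) follows from (i) by a diagonal argument.

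For (iii), we drop the superscripts $\nu,\kappa$. By \eqref{close} and the choice of $N_j$ and $\eta_j$,
\[
\|P_{N_j}U-U_{j-1}\|_{X_T}\le2N_j^2\eta_j+2^{-j}/R_j\le3\cdot2^{-j}/R_j .
\]
As $\|U_{j-1}\|_{X_T}\le R_j$, \eqref{alg} gives
\[
\cN(P_{N_j}U,P_{N_j}U)-\cN(U_{j-1},U_{j-1})\to0\quad\text{in }L^{p/2}(0,T;\cW^{-1}).
\]
In equation \eqref{eff} for $U_{j-1}$, all the linear terms converge as distributions. Indeed, $U_{j-1}\to U$ in $Y_T$, $\sA_{j-1}\to\sI(\nu,\kappa)$ by Proposition \ref{PRG}(c), and $Z_{j-1}\to(B_1,B_2)$ almost surely in $C_tH^{-2}$. So the nonlinear term converges as well, and (iii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Since $\sA_{j-1}^{\nu,0}\in\cQ_{\mu_j}$ and $B_2=0$, the energy identity gives
\[
\|\theta_{j-1}^{\nu,0}(t)\|_{L^2}\le e^{-\mu_jt}\|\theta^\ini\|_{L^2}.
\]
By \eqref{close} and $\eta_j\le2^{-j}\mu_j$, there are $c_T,C_T>0$ such that
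\[
\Big(\frac1T\int_0^T\|\theta^{\nu,0}\|_{L^2}^2dt\Big)^{1/2}\le(1-c_T\mu_j)\|\theta^\ini\|_{L^2}+C_T2^{-j}\mu_j .
\]
For large $j$ the right side is less than $\|\theta^\ini\|_{L^2}$. Now let $\theta_i=\theta^{\nu_i,\kappa_i,J_i}$. Its $L^2$ norm is non-increasing, so
\[
2\kappa_i\int_0^T\|\nabla\theta_i\|_{L^2}^2dt=\|\theta^\ini\|_{L^2}^2-\|\theta_i(T)\|_{L^2}^2\ge\|\theta^\ini\|_{L^2}^2-\frac1T\int_0^T\|\theta_i\|_{L^2}^2dt .
\]
By (i), $\theta_i\to\theta^{\nu,0}$ in $L^2_tL^2_x$. Hence the right side has a positive limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
We may assume $\eta<1$. Let $\mathcal K\subset\cQ$ be a small closed neighborhood of $\sI(\Phi_\cT([0,1]^2))$. We claim that all data $(\sA,U^\ini,0)$ with $\sA\in\mathcal K$ and $\|U^\ini\|_{H^s}\le R$ have solutions on $[0,T]$, with norms at most some $R_*$. For $n=2$ this is Lemma \ref{Lbasic}(b).

For $n=3$, note from \eqref{flow} that the ellipticity constant $\bar\mu$ of $\mathcal K$ tends to infinity with $\cT$. We have
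\[
\|e^{-t\Lambda_\sA}F\|_0\le C(\bar\mu t)^{-\beta/2}\|F\|_{-\beta}\qquad(0\le\beta\le1).
\]
Taking $\beta=\alpha$ for the datum and $\beta=1$ for the terms in \eqref{alg}, we see that the Duhamel map is a contraction on the unit ball of $X_T$ once $\cT$ is large.

By Lemma \ref{Lbasic}(d) and compactness, there is $\delta>0$ such that the $2\delta$-neighborhood of $\sI(\Phi_\cT([0,1]^2))$ lies in $\mathcal K$, and changing $\sA\in\mathcal K$ by at most $\delta$ changes the solution by at most $\eta/2$ in $Y_T$. We run the construction above with this $\delta$ and with
\[
R_0=\max\{1,R,R_*\},\qquad T_0=\max\{1,T\},\qquad \eta_0=\eta.
\]
On $\bigcap_jE_j$, Proposition \ref{PRG}(a) gives \eqref{start} with $j_0=1$ for all large $J$. Hence \eqref{close} yields
\[
\|U^{\nu,\kappa}-\bar U\|_{Y_T}\le2\eta_1+\eta/2\le\eta.
\]
Finally, for $\nu=\kappa=0$ the function $\kappa(t)=\varrho\,\nu(t)$ solves \eqref{flow} precisely when $\varrho(1+\varrho)=2(n+2)/n$. This proves \eqref{Pr}.
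\end{proof}

\subsection{Homogenization to prove Proposition \ref{Pstep}}

\subsubsection{Choice of parameters}
We use the fast time $\tau=\lambda^2t$ and the phase $\phi=\lambda\xi\cdot x$. The symbol of $\Lambda=\Lambda_\sA$ at $\lambda\zeta$ is $\lambda^2\sL(\zeta)$, where
\begin{equation}\label{micro}
\sL(\zeta)=\sA(\zeta)+\vartheta|\zeta|^{2m}\Pi_\zeta^u,\qquad \vartheta=\gamma\lambda^{2m-2}.
\end{equation}
We treat $(\sA,\vartheta)\in\cQ_\mu\times[0,1]$ as a parameter and write $M=\sL(\xi)$.

Extend the Brownian motion $\tilde W(\tau)=\lambda W(\tau/\lambda^2)$ independently to $\tau<0$. This may enlarge the probability space, which does not affect the conclusions. Let $y$ be the stationary solution of $dy=-y\,d\tau+d\tilde W$. For all parameters simultaneously we define
\[
\bar a(\tau)=g\,y(\tau)+g\int_{-\infty}^\tau e^{-(\tau-\sigma)M}(\mathrm{Id}-M)y(\sigma)\,d\sigma,\qquad a(\tau)=\bar a(\tau)-e^{-\tau M}\bar a(0).
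\]
Both processes solve $da=-Ma\,d\tau+g\,d\tilde W$ in $\mathbb V_\xi$. The first is stationary, and $a(0)=0$. Therefore
\begin{equation}\label{z}
z(t,x)=\lambda\,a(\lambda^2t)\sin\phi\quad\text{satisfies}\quad dz+\Lambda z\,dt=dZ^\lambda,\quad\cN(z,z)=0,\quad\cB z=0 .
\end{equation}
The process $\bar a$ and its Lipschitz constant in $(\sA,\vartheta)$ are bounded by $Cg\,\bar y$, where
\[
\bar y(\tau)=|y(\tau)|+\int_{-\infty}^\tau e^{-\mu(\tau-\sigma)/2}|y(\sigma)|\,d\sigma .
\]

Let $K$ and $\varkappa$ be the constants of Lemma \ref{Llin}, and put $K'=2C^2K$ with the constant $C$ just introduced. Define the stationary processes
\[
\Theta(\tau)=\sup_{\sigma\le\tau}\exp\int_\sigma^\tau(K'g^2\bar y^2-\varkappa),\qquad
\Gamma(\tau)=\sup_{\sigma\in\R}e^{-\varkappa|\tau-\sigma|}\big(\Theta(\sigma)+\bar y(\sigma)\big).
\]
We claim that $g_0(\mu)$ can be chosen so that
\begin{equation}\label{mom}
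\E\,\Gamma(0)^{3p_*}<\infty\qquad\text{for }g\le g_0(\mu).
\end{equation}

Indeed, let $\varpi(\sigma)=e^{-\mu\operatorname{dist}(\sigma,I)/2}$ for an interval $I$. Then $\int_I\bar y^2\le C\int_\R\varpi|y|^2$. The covariance operator of $\varpi^{1/2}y$ on $L^2(\R)$ has norm at most $1$ and trace at most $C(|I|+1)$. Diagonalizing it and using $(1-x)^{-1/2}\le e^x$ on $[0,\frac12]$, we obtain
\[
\E\exp\Big(\beta\int_I\bar y^2\Big)\le e^{C\beta(|I|+1)}\qquad\text{for }0\le\beta\le\beta_0(\mu).
\]
Consequently, for small $g$,
\[
\E\,\Theta(0)^{3p_*}\le\sum_{i\ge0}\exp\big(3p_*[-\varkappa i+CK'g^2(i+2)]\big)<\infty .
\]
Moreover, $\sup_{[0,1]}\Theta\le e^\varkappa\Theta(1)$, and $\sup_{[0,1]}\bar y$ has all moments. Summing over unit intervals proves \eqref{mom}.

By stationarity and Chebyshev's inequality there is $K_0$, independent of $\lambda$, such that with probability at least $1-\eta/2$
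\begin{equation}\label{event1}
\Gamma(0)+\|\Gamma(\lambda^2\cdot)\|_{L^{3p_*}(0,T_*)}\le K_0 .
\end{equation}
We work on this event. Since $|a(\tau)|\le Cg(\bar y(\tau)+e^{-\mu\tau}\bar y(0))$, the hypotheses \eqref{maj} of Lemma \ref{Llin} hold for all parameters, with $C_*$ depending only on $\mu$ and $K_0$. We shall repeatedly use the consequence
\begin{equation}\label{temp}
\int_{-\infty}^\tau(1+\tau-\sigma)^2e^{-\mu(\tau-\sigma)/4}\,\Gamma(\sigma)^i\,d\sigma\le C\,\Gamma(\tau)^i\qquad(0\le i\le4).
\end{equation}
It remains to choose a truncation level $N$, and after that $\lambda>16N$.

\subsubsection{Perturbation}
Let $V$ range over a bounded subset of $C([0,T];\cP_{2N})$. Below, $O(\cdot)$ refers to the norm $\|\cdot\|_0$, with constants that may depend on $N$ and on this subset but not on $\lambda$. We abbreviate $\Gamma=\Gamma(\lambda^2t)$.

Define $w_1$ and $w_2$, with zero initial values, by
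\begin{align*}
\partial_tw_1+\Lambda w_1&=-\cN_s(z,V),\\
\partial_tw_2+\Lambda w_2&=-P_{>\lambda/2}\big[\cN_s(z,w_1)+\cN_s(V,w_1)+\cN(w_1,w_1)\big].
\end{align*}
Their frequencies have the form $k+l\lambda\xi$ with $|k|\le4N$, where $|l|=1$ for $w_1$ and $|l|\in\{1,2\}$ for $w_2$. We call $|l|$ the harmonic. All these frequencies are damped at a rate of at least $\mu\lambda^2/4$.

Since $\|\cN_s(z,V)\|_0\le C\lambda^2|a|\|V\|_0$, we have, with $C$ \emph{independent of $N$},
\begin{equation}\label{w1}
\|w_1(t)\|_0\le C\,\Gamma\int_0^t\lambda^2e^{-\mu\lambda^2(t-t')/8}\|V(t')\|_0\,dt'.
\end{equation}
The temperature component of $w_1$ is driven only by $z\cdot\nabla$ applied to that of $V$. It is therefore $O(\lambda^{-1}\Gamma)$.

Let $w$ be divergence-free with frequencies as above. Then $a\cdot(k+l\lambda\xi)=a\cdot k$, and $l\lambda\,\xi\cdot\hat w=-k\cdot\hat w$ at that frequency. It follows that $\cN_s(z,w)=O(\lambda\Gamma\|w\|_0)$. So the source of $w_2$ is $O(\lambda\Gamma^2)$, and \eqref{temp} gives
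\begin{equation}\label{w2}
w_1=O(\Gamma),\qquad w_2=O(\lambda^{-1}\Gamma^2).
\end{equation}

Write $\mathcal E(U)=\partial_tU+\Lambda U+\cN(U,U)-\cB U$; identities involving it are understood after integration in time. By \eqref{z},
\begin{equation}\label{res}
\mathcal E(z+V+w_1+w_2)=\partial_tZ^\lambda+\mathcal E(V)+\cR[V]+F_1,
\end{equation}
where
\begin{align*}
\cR[V]&=P_{\lambda/2}\big[\cN_s(z,w_1)+\cN(w_1,w_1)+\cN_s(z,w_2)\big],\\
F_1&=P_{>\lambda/2}\cN_s(z,w_2)+\cN_s(V+w_1,w_2)+\cN(w_2,w_2)-\cB(w_1+w_2).
\end{align*}
The first and last terms of $F_1$ are $O(\Gamma^3)$ and have frequencies above $\lambda/2$. For the other two we use \eqref{alg} and \eqref{w2}. This gives
\begin{equation}\label{F1}
\|F_1\|_{-1}\le C_N\lambda^{-1}\Gamma^4 .
\end{equation}

\subsubsection{Reynolds stress}
We now identify $\cR[V]$. Consider one mode $b(t)e^{ik\cdot x}$ of $V$, so that $b\perp k$, and let $q=k/\lambda$. The functions $\sL$ and $\Pi$ are even. Hence, by \eqref{fiber}, this mode contributes $\sum_\pm\rho(\pm q)e^{i(k\pm\lambda\xi)\cdot x}$ to $w_1$, where
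\[
\rho(q)=-\frac12\int_0^\tau e^{-(\tau-\sigma)\sL(\xi+q)}\Pi_{\xi+q}H(a(\sigma),\xi+q)\,b(\sigma/\lambda^2)\,d\sigma .
\]
Incompressibility gives $\xi\cdot(\rho(q)+\rho(-q))=-q\cdot(\rho(q)-\rho(-q))$. Therefore the $k$-th coefficient of $\cN_s(z,w_1)$ is
\[
-\frac\lambda2\,\Pi_kH(a(\tau),k)\big(\rho(q)-\rho(-q)\big).
\]
By Taylor's formula and \eqref{temp}, up to $O(\lambda^{-1}\Gamma^2)$ this equals
\begin{equation}\label{Rlin}
\frac12\,\Pi_kH(a(\tau),k)\int_0^\tau(k\cdot\nabla_\zeta)\big(e^{-(\tau-\sigma)\sL(\zeta)}\Pi_\zeta H(a(\sigma),\zeta)\big)\Big|_{\zeta=\xi}b(\sigma/\lambda^2)\,d\sigma .
\end{equation}

For the remaining terms, define the $\mathbb V_\xi$-valued fields $\mathsf c$ and $\mathsf d$, vanishing at $\tau=0$, by
\[
\partial_\tau\mathsf c+M\mathsf c=-(\xi\cdot V)\,a,\qquad \partial_\tau\mathsf d+M\mathsf d=(\xi\cdot V)\,\mathsf c .
\]
Setting $q=0$ in $\rho$ shows that $w_1=\mathsf c\cos\phi+O(\lambda^{-1}\Gamma)$. The first harmonic of $w_2$ is driven only by
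\[
-\cN_s(V,w_1)=\lambda(\xi\cdot V)\,\mathsf c\sin\phi+O(\Gamma).
\]
It therefore equals $\lambda^{-1}\mathsf d\sin\phi+O(\lambda^{-2}\Gamma)$. The second harmonic of $w_2$ does not contribute to $\cR[V]$. Writing $\cN$ in divergence form, we conclude that
\begin{equation}\label{Rquad}
P_{\lambda/2}\big[\cN(w_1,w_1)+\cN_s(z,w_2)\big]=\tfrac12\,\mathbb P\dv(\mathsf c\otimes\mathsf c+a\otimes\mathsf d+\mathsf d\otimes a)+O(\lambda^{-1}\Gamma^2).
\end{equation}
In particular, \eqref{Rlin} and \eqref{Rquad} imply
\begin{equation}\label{RLip}
\cR[V]-\cR[V']=O\big(\Gamma^2(\|V-V'\|_{C_t\cW^0}+\lambda^{-1})\big).
\end{equation}

Suppose next that $V$ also ranges over an equicontinuous family. In \eqref{Rlin}, $\mathsf c$ and $\mathsf d$, we freeze $V$ at time $t$, replace $a$ by $\bar a$, and extend the integrals to $-\infty$. Splitting the integrals at $\tau-\sigma=\lambda$ shows that the error is $O(\Gamma^2(o(1)+e^{-c\lambda^2t}))$. By \eqref{event1} it tends to zero in $L^1(0,T)$.

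After this replacement, \eqref{Rlin} becomes $\Xi_1(\tau,k)b(t)$ with a stationary matrix $\Xi_1$. By \eqref{eddy} and \eqref{micro},
\[
\E\,\Xi_1(\tau,k)\Pi_k=g^2\sE_\xi[\sA](k)+O(\vartheta).
\]
The main term of \eqref{Rquad} becomes $\frac12\mathbb P\dv((\xi\cdot V(t))^2\,\Xi_2(\tau))$, where
\[
\Xi_2=\chi\otimes\chi+\bar a\otimes\psi+\psi\otimes\bar a,\qquad \dot\chi+M\chi=-\bar a,\qquad\dot\psi+M\psi=\chi,
\]
and $\chi,\psi$ are stationary. In It\^o's formula for $\Xi_2$, the terms $\bar a\otimes\chi$ and $\chi\otimes\bar a$ cancel, leaving
\[
d\Xi_2=-(M\Xi_2+\Xi_2M^T)\,d\tau+g\,(d\tilde W\otimes\psi+\psi\otimes d\tilde W).
\]
Taking expectations and using that $M$ is coercive on $\mathbb V_\xi$, we obtain
\begin{equation}\label{cancel}
\E\,\Xi_2=0 .
\end{equation}

Let $\Xi$ collect the finitely many entries of $\Xi_2$ and of $\Xi_1(\cdot,k)$, $|k|\le2N$. It is stationary and ergodic. Both $\Xi$ and its Lipschitz constant in $(\sA,\vartheta)$ are bounded by $C_N\Gamma^2$. Birkhoff's theorem, applied on a finite net of parameters, shows that
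\[
D_\lambda=\sup_{\sA,\vartheta}\ \sup_{t\le T_*}\Big|\int_0^t(\Xi(\lambda^2t')-\E\,\Xi)\,dt'\Big|
\]
tends to zero in probability. Here we use that the law of $\tilde W$ does not depend on $\lambda$.

Choose $\epsilon_\lambda\to0$ with $\Pb(D_\lambda>\epsilon_\lambda)\le\eta/2$. The event in Proposition \ref{Pstep} is the intersection of $\{D_\lambda\le\epsilon_\lambda\}$ with \eqref{event1}. On this event we approximate $V$ uniformly by step functions in time, and we use $\vartheta\to0$. This yields
\begin{equation}\label{avg}
\sup_{t\le T}\Big\|\int_0^t\big(\cR[V]-g^2\sE_\xi[\sA](D)V\big)\,dt'\Big\|_0\longrightarrow0\qquad(\lambda\to\infty),
\end{equation}
where $\sE_\xi[\sA](D)$ is the multiplier with symbol $\sE_\xi[\sA]$. The convergence is uniform in the realization, in $\sA$, in $T\le T_*$, and in $V$ from a bounded equicontinuous family.

\subsubsection{Correction to an exact solution}
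Let $U'$ be as in Proposition \ref{Pstep}, and let $N\ge2N_0$. Put
\[
V_0=P_NU',\qquad v(t)=-\int_0^t\big(\cR[V_0]-g^2\sE_\xi[\sA](D)V_0\big)\,dt',\qquad V=V_0+v .
\]
By Lemma \ref{Lbasic}(c) and \eqref{avg}, for fixed $N$ we have $v\to0$ uniformly in $C([0,T];\cP_{2N})$. Equation \eqref{eff} for $U'$ gives $\mathcal E(V)+\cR[V]=\partial_tZ+F_2$, where
\[
F_2=(\Lambda-\cB)v+(\cR[V]-\cR[V_0])+\cN(V,V)-P_N\cN(U',U').
\]
By \eqref{alg},
\[
\|\cN(V_0,V_0)-P_N\cN(U',U')\|_{-1}\le4\|U'\|_0\|P_{>N/2}U'\|_0.
\]
Combining this with Lemma \ref{Lbasic}(c), \eqref{event1}, \eqref{F1} and \eqref{RLip}, we obtain
\begin{equation}\label{small}
\|P_{>N}U^\ini\|_{-\alpha}+\|F_1+F_2\|_{L^{p/2}(0,T;\cW^{-1})}\le CN^{-c}+o(1).
\end{equation}
Here $C$ does not depend on $N$, and $o(1)\to0$ uniformly as $\lambda\to\infty$ with $N$ fixed.

Set $\tilde V=V+w_1+w_2$. By \eqref{res}, the field $U=z+\tilde V+r$ is a solution with data $(\sA,U^\ini,Z+Z^\lambda)$ provided that $r(0)=P_{>N}U^\ini$ and
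\[
\partial_tr+\Lambda r+\cN_s(z,r)=\cB r-\cN_s(\tilde V,r)-\cN(r,r)-F_1-F_2 .
\]
By Lemma \ref{Llin}, the propagator of the left side satisfies \eqref{kernel} with $\cG=C\Gamma^3$. By \eqref{w1} and \eqref{w2}, for large $\lambda$ we have
\[
\|\tilde V(t)\|_0\le\cG(t)f(t),\qquad\|f\|_{L^p}\le C(R+1),
\]
with $C$ independent of $N$ and $\lambda$. So the constants in Lemma \ref{Lstab} are independent of $N$ and $\lambda$. For large $N$, and then large $\lambda$, that lemma and \eqref{small} give a solution with $\|r\|_{X_T}\le CN^{-c}+o(1)$.

Finally,
\[
U-U'=z+w_1+w_2+v-P_{>N}U'+r .
\]
The first three terms have frequencies above $\lambda/2$. Their velocity components are $O(\lambda\Gamma^2)$, and their temperature components are $O(\lambda^{-1}\Gamma^2)$. They therefore tend to zero in $Y_T$, and $\|U-U'\|_{Y_T}\le CN^{-c}+o(1)$. We choose $N$, and then $\lambda$, so that this is at most $\eta$. For fixed $N$ and $\lambda$, all terms of $U$ are bounded in $X_T$ by a constant $R'$. This completes the proof of Proposition \ref{Pstep}.\qed

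\section{Appendix}

\subsection{Linearization around a random shear}
\begin{lemma}\label{Llin}
For every $\mu\in(0,1]$ there are $K\ge1$ and $\varkappa\in(0,\mu/100]$ with the following property. Let $\sA\in\cQ_\mu$, $\xi\in\mathbb D$ and $\lambda\in\mathbb N$. Let $a:[0,\infty)\to\mathbb V_\xi$ be continuous, and let $\Gamma\ge1$ satisfy, for $0\le\sigma\le\tau$,
\begin{equation}\label{maj}
\Big|\log\frac{\Gamma(\tau)}{\Gamma(\sigma)}\Big|\le\varkappa(\tau-\sigma),\qquad |a(\tau)|+\exp\int_\sigma^\tau(K|a|^2-\varkappa)\le C_*\Gamma(\tau).
\end{equation}
Let $S(t,t')$ be the propagator of $\partial_tr+\Lambda_\sA r+\cN_s(z,r)=0$, where $z=\lambda a(\lambda^2t)\sin(\lambda\xi\cdot x)$. Then, with $\cG(t)=C(\mu,C_*)\Gamma(\lambda^2t)^3$,
\begin{equation}\label{kernel}
\|S(t,t')F\|_0\le\cG(t)\,\cG(t')\,(t-t')^{-\beta/2}\|F\|_{-\beta}\qquad(0\le\beta\le1).
\end{equation}
\end{lemma}

\begin{proof}
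The equation couples only frequencies that differ by multiples of $\lambda\xi$. We write one such family as $\lambda\zeta_l$, where $\zeta_l=q+l\xi$, $l\in\mathbb Z$, and $|q\cdot\xi|\le|\xi|^2/2$. Then $|\zeta_l|\ge\max\{|q|,|l|/2\}$. In the fast time, the coefficients $r_l\perp\zeta_l$ solve
\begin{equation}\label{fiber}
\dot r_l+\sL(\zeta_l)r_l=-\tfrac12\Pi_{\zeta_l}\big[(a\cdot q)(r_{l-1}-r_{l+1})+a\ \xi\cdot(r_{l-1}+r_{l+1})\big],
\end{equation}
with $\sL$ as in \eqref{micro}. Incompressibility gives
\begin{equation}\label{inc}
\xi\cdot r_l=-q\cdot r_l/l\qquad(l\ne0).
\end{equation}
Let $\|\cdot\|$ denote the $\ell^1$ norm. It suffices to prove that, if $r(\sigma)$ is supported on a single index $l$, then
\begin{equation}\label{goal}
\|r(\tau)\|\le C\,\Gamma(\tau)^3\Gamma(\sigma)^3\min\{1,|\zeta_l|^{-1}(\tau-\sigma)^{-1/2}\}\,\|r(\sigma)\|.
\end{equation}
The differential inequalities below are justified by truncating \eqref{fiber} to $|l|\le L$ and letting $L\to\infty$. We shall fix $q_0=q_0(\mu)\le\frac12$, and then $K$ large and $\varkappa=\mu q_0^2/100$.

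\emph{Step 1: a weighted estimate for $|q|\le q_0$.} Let $r'=(r_l)_{l\ne0}$. Define
\[
(\mathcal Jr')_l=(-1)^lr_{-l},\qquad r^\pm=\tfrac12(r'\pm\mathcal Jr'),
\]
and put $x_0=|r_0|$, $x_\pm=\|r^\pm\|$ and $\hat x_\pm=\sum_l|l||r_l^\pm|$.

Adding $\zeta\otimes\zeta$ to $\sL(\zeta)$ does not change \eqref{fiber} and makes the symbol coercive on all of $\mathbb C^{n+1}$. Let $D_l=D_{-l}$ be the modified symbol at $l\xi$. It differs from the modified symbol at $\zeta_l$ by $O(|q||l|)$. Also $\Pi_{\zeta_l}=\Pi_\xi+O(|q|)$ for $l\ne0$. By \eqref{inc}, the equations with $l\ne0$ become
\[
\dot r_l+D_lr_l+\tfrac12\Pi_\xi\Big[(a\cdot q)(r_{l-1}-r_{l+1})-a\ q\cdot\Big(\frac{r_{l-1}}{l-1}+\frac{r_{l+1}}{l+1}\Big)\Big]=f_l+f_l^0,
\]
where terms with index $0$ are omitted on the left. Here
\[
\|f\|\le C|q|(\hat x_++\hat x_-)+C|q|^2|a|(x_++x_-),
\]
and $f^0$ is supported on $l=\pm1$, with
\[
f^0_{\pm1}=-\tfrac12\Pi_{\zeta_{\pm1}}\big[\pm(a\cdot q)r_0+a\ \xi\cdot r_0\big].
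\]

The left side commutes with $\mathcal J$. Moreover, $\|f^0\|\le C|a|x_0$, whereas $\|f^0+\mathcal Jf^0\|\le C|q||a|x_0$. By \eqref{inc}, the equation for $r_0$ involves $r'$ only through $r_1-r_{-1}=2r_1^+$. Hence
\begin{align*}
\dot x_0&\le-\mu|q|^2x_0+C|q||a|x_+,\\
\dot x_+&\le-\mu\hat x_++C|q|(\hat x_++\hat x_-)+C|q||a|(x_0+x_++|q|x_-),\\
\dot x_-&\le-\mu\hat x_-+C|q|(\hat x_++\hat x_-)+C|a|(x_0+|q|x_++|q|x_-).
\end{align*}
Let $x_1=x_++4C\mu^{-1}|q|x_-$. If $q_0$ is small, then
\[
\dot x_1\le-\tfrac\mu2x_1+C'|q||a|(x_0+x_1).
\]
By Young's inequality,
\[
\tfrac12\tfrac d{d\tau}(x_0^2+x_1^2)\le|q|^2\big(K|a|^2-\tfrac\mu4\big)(x_0^2+x_1^2).
\]
The point is that the growth rate is only quadratic in $a$ and carries the factor $|q|^2$. If $r(\sigma)$ is supported on $l=0$, then \eqref{maj} gives
\[
x_0(\tau)\le C\,\Gamma(\tau)e^{-\mu|q|^2(\tau-\sigma)/8}x_0(\sigma).
\]

\emph{Step 2: removal of the weight for $|q|\le q_0$.} Directly from \eqref{fiber} and \eqref{inc},
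\[
\tfrac d{d\tau}\|r'\|\le(K|a|^2-\tfrac\mu8)\|r'\|+C|a|x_0.
\]
By \eqref{maj},
\begin{equation}\label{fast}
\|r'(\tau)\|\le C\,\Gamma(\tau)\Big[e^{-\frac\mu{16}(\tau-\sigma)}\|r'(\sigma)\|+\int_\sigma^\tau e^{-\frac\mu{16}(\tau-\sigma')}|a|x_0\,d\sigma'\Big].
\end{equation}
Note that $\mu q_0^2/8+2\varkappa<\mu/16$. Together with Step 1, this gives
\begin{equation}\label{A}
\|r(\tau)\|\le C\,\Gamma(\tau)^3e^{-\mu|q|^2(\tau-\sigma)/8}\|r(\sigma)\|\qquad\text{if }r'(\sigma)=0 .
\end{equation}

Suppose instead that $r_0(\sigma)=0$. Let $r^f$ solve the equations with $l\ne0$, with the same initial value and with $r_0$ set to zero. It obeys \eqref{fast} without the integral. The difference $r-r^f$ solves \eqref{fiber} with a source at $l=0$ of size at most $C|q||a|\|r^f\|$. Duhamel's formula and \eqref{A} bound it by
\[
C\,\Gamma(\tau)^3\Gamma(\sigma)^2|q|\,e^{-\mu|q|^2(\tau-\sigma)/8}\|r(\sigma)\|.
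\]
Therefore
\begin{equation}\label{Bb}
\|r(\tau)\|\le C\,\Gamma(\tau)^3\Gamma(\sigma)^2\min\{1,(\tau-\sigma)^{-1/2}\}\|r(\sigma)\|\qquad\text{if }r_0(\sigma)=0 .
\end{equation}

\emph{Step 3: the case $|q|>q_0$.} Now the right side of \eqref{fiber} has norm at most $C|q||a|\|r\|$. Hence $\frac d{d\tau}\|r\|\le(K|a|^2-\frac34\mu|q|^2)\|r\|$, and
\begin{equation}\label{Cc}
\|r(\tau)\|\le C\,\Gamma(\tau)e^{-\mu|q|^2(\tau-\sigma)/2}\|r(\sigma)\|.
\end{equation}

\emph{Step 4: conclusion.} Estimates \eqref{A}--\eqref{Cc} give \eqref{goal} with the minimum replaced by $1$. They give all of \eqref{goal} when $|q|\le q_0$ and $|l|\le1$.

In the remaining cases $|\zeta_l|\ge q_0$. We subtract the free solution $e^{-(\tau-\sigma)\sL(\zeta_l)}r(\sigma)$, which satisfies \eqref{goal}. The remainder is driven, at time $\sigma'$, by a source of size
\[
C\max\{1,|q|\}\,|a(\sigma')|\,e^{-\mu|\zeta_l|^2(\sigma'-\sigma)}\|r(\sigma)\|
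\]
at the indices $l\pm1$. These are non-zero when $|q|\le q_0$. By \eqref{Bb} or \eqref{Cc}, the remainder is at most $C\,\Gamma(\tau)^3\|r(\sigma)\|$ times
\[
\int_\sigma^\tau\Gamma(\sigma')^3(\tau-\sigma')^{-1/2}e^{-\mu|\zeta_l|^2(\sigma'-\sigma)}d\sigma'\le C\,\Gamma(\sigma)^3|\zeta_l|^{-2}(\tau-\sigma)^{-1/2}.
\]
This proves \eqref{goal}.
\end{proof}

\subsection{Nonlinear stability}
\begin{lemma}\label{Lstab}
Let $T\le T_*$. Suppose that $S$ satisfies \eqref{kernel} with $\cG\ge1$, that $\|\tilde V(t)\|_0\le\cG(t)f(t)$, and that
\[
\cG(0)+\|\cG\|_{L^{p_*}(0,T)}+\|f\|_{L^p(0,T)}\le K_1.
\]
There are $\delta_0,C>0$, depending only on $K_1$ and $T_*$, such that the following holds. If
\[
\delta=\|r^\ini\|_{-\alpha}+\|F\|_{L^{p/2}(0,T;\cW^{-1})}\le\delta_0,
\]
then the equation
\[
r(t)=S(t,0)r^\ini+\int_0^tS(t,t')\big[F+\cB r-\cN_s(\tilde V,r)-\cN(r,r)\big]dt'
\]
has a solution with $\|r\|_{X_T}\le C\delta$.
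\end{lemma}

\begin{proof}
Define
\[
\mathcal Ih(t)=\cG(t)\int_0^t(t-t')^{-1/2}\cG(t')^2h(t')\,dt',\qquad \frac1\varrho=1-\frac1p-\frac3{p_*}.
\]
By \eqref{exps}, $1<\varrho<2$. By the inequalities of H\"older and Young, $\mathcal I$ maps $L^{p/2}$ to $L^p$. Restricted to an interval of length $\ell$, its norm is at most $C\ell^{1/\varrho-1/2}$.

By \eqref{alg}, the part of the equation that is linear in $r$ is dominated by $\mathcal I((1+2f)\|r\|_0)$. Split $[0,T]$ into a bounded number of intervals, on each of which this operator has norm at most $\frac12$ on $L^p$. Solving on these intervals successively inverts the linear part on $X_T$, with a bound depending only on $K_1$ and $T_*$.

By \eqref{exps}, $\cG(t)t^{-\alpha/2}\in L^p$, so the terms containing $r^\ini$ and $F$ have norm at most $C\delta$. The quadratic term is a bounded bilinear map on $X_T$. The contraction mapping theorem completes the proof.
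\end{proof}

\subsection{Proof of Lemma \ref{Lbasic}}\label{Sbasic}
The semigroup $e^{-t\Lambda_\sA}$ satisfies \eqref{kernel} with constant $\cG$. Thus the linear part of the preceding proof, applied to the difference of two solutions, gives uniqueness in $X_T$.

For $v=U-Z$ we have the usual a priori estimates
\begin{align*}
\tfrac d{dt}\|v\|_{L^2}^2+\mu\|v\|_{\dot H^1}^2&\le C(1+\|v\|_{L^2}^2),\\
\tfrac d{dt}\|v\|_{\dot H^s}^2+\mu\|v\|_{\dot H^{s+1}}^2&\le C(1+\|v\|_{\dot H^s}^2+\|U\otimes U\|_{H^s}^2).
\end{align*}
Since $s>\frac n2-1$, the Fujita--Kato argument \cite{FK64}, which uses only the ellipticity of $\sA$, gives a local solution in $C_tH^s\cap L_t^2H^{s+1}$. Its existence time and norm are uniform over $\mathcal D$. By \eqref{sp} this space embeds in $L^{\tilde p}_t\cW^0$ for some $\tilde p>p$. So the $X_T$ norm is at most $1$ for small $T$, which is (b) for $n=3$.

The bound $\|U\otimes U\|_{H^s}\le C\|U\|_0\|U\|_{H^s}$ continues the solution as long as its $X_T$ norm is finite. This proves (a). For $n=2$ we also have
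\[
\|U\otimes U\|_{H^s}\le C\|U\|_{H^{(1+s)/2}}^2\le C\|U\|_{H^1}\|U\|_{H^s},
\]
and Gr\"onwall's inequality gives (b).

For (c), we apply Duhamel's formula to $P_{>N}U$. We use the tail bound after \eqref{exps}, the estimate \eqref{alg}, and
\[
\|e^{-t\Lambda_\sA}P_{>N}F\|_0\le CN^{-c}t^{-(1+c)/2}\|F\|_{-1}.
\]
For small $c$ this kernel lies in $L^{p/(p-1)}$, so it maps $L^{p/2}$ to $L^p$. Equicontinuity holds because $\partial_tP_N(U-Z)$ is bounded in $L^{p/2}$ and $p>2$.

By (c), the solutions in (d) are precompact in $X_T$. Every limit point solves \eqref{eff} with the limiting data, and uniqueness gives (d).\qed

\subsection{Proof of Proposition \ref{PRG}}\label{SRG}
\emph{Step 1: the eddy symbol at an isotropic point.} Let $\sA=\sI(\nu,\kappa)$. By scaling in \eqref{eddy}, $\sE_\xi=|\xi|^{-4}\sE_\omega$, where $\omega=\xi/|\xi|$. Let $e$ run through an orthonormal basis of $\mathbb V_\xi$. We write $k_e=k\cdot e$, $k_\omega=k\cdot\omega$ and $b_\omega=b\cdot\omega$. For the unit vector $\omega$,
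\[
\E[\mathfrak a(\sigma)\otimes\mathfrak a(0)]=\frac{e^{-\nu\sigma}}{2\nu}\sum_ee\otimes e.
\]
So for a velocity vector $b\perp k$,
\[
\sE_\omega(k)b=\frac1{4\nu^2}\Pi_k\sum_eH(e,k)\,(k\cdot\nabla_\zeta)\frac{\Pi_\zeta H(e,\zeta)b}{|\zeta|^2+1}\Big|_{\zeta=\omega}.
\]
We have $H(e,\omega)b=b_\omega e$, $H(e,k)b=k_eb$, and $(k\cdot\nabla_\zeta)\Pi_\zeta e=-k_e\omega$ at $\zeta=\omega$. Hence the derivative equals
\[
\tfrac12\big[k_e(b-2b_\omega\omega)-k_\omega b_\omega e\big].
\]
Applying $H(e,k)$ gives $\frac12[k_e^2(b-2b_\omega\omega)-4k_ek_\omega b_\omega e]$. Since $\sum_ek_ee=k-k_\omega\omega$,
\begin{equation}\label{Eu}
\sE_\omega(k)b=\frac1{8\nu^2}\Pi_k\big[(|k|^2-k_\omega^2)b+(6k_\omega^2-2|k|^2)b_\omega\omega\big].
\end{equation}
On the temperature component, $H(e,\zeta)=e\cdot\zeta$ vanishes at $\zeta=\omega$. There \eqref{eddy} gives
\begin{equation}\label{Et}
\sE_\omega(k)=\frac{|k|^2-k_\omega^2}{4\nu(\nu+\kappa)} .
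\end{equation}

Give the coordinate vectors in $\mathbb D$ the weight $w_\xi=\frac{4-n}{n(n+2)}$, and the diagonal vectors the weight $w_\xi=\frac2{n(n+2)}$. These weights sum to one. The weighted averages of $\omega_1^2$, $\omega_1^4$ and $\omega_1^2\omega_2^2$ are
\[
\frac1n,\qquad \frac3{n(n+2)},\qquad \frac1{n(n+2)}.
\]
By symmetry, all second and fourth moments then agree with those of the uniform measure on the sphere. The bracket in \eqref{Eu} therefore averages to
\[
\Big(1-\frac3n+\frac6{n(n+2)}\Big)|k|^2b=\frac{n-1}{n+2}|k|^2b.
\]
Let $\hat\sE_\xi=\frac{2|\xi|^4}{n-1}\sE_\xi$, so that $g_j^2\sE_{\xi_j}=h_j\hat\sE_{\xi_j}$ by \eqref{trace}. With \eqref{Et} we obtain
\[
\mathsf F(\sI(\nu,\kappa))=\sI\Big(\frac1{4(n+2)\nu^2},\frac1{2n\nu(\nu+\kappa)}\Big),\qquad\text{where }\ \mathsf F=\sum_{\xi\in\mathbb D}w_\xi\hat\sE_\xi .
\]
Thus, by \eqref{flow}, $\bar\sA(t)=\sI(\Phi_{t-\fs_J}(\nu,\kappa))$ solves $\dot{\bar\sA}=\mathsf F(\bar\sA)$.

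\emph{Step 2: discretization.} On $[0,\cT]\times[0,1]^2$, both components of $\Phi$ are at most some $C_0$ and increase at a rate of at least some $c_0\in(0,1]$. For an admissible triple it follows that
\[
\Phi_{t-\fs_J}(\nu,\kappa)\in[c_0t,C_0]^2\qquad(\fs_J\le t\le\cT).
\]
Choose decreasing $\mu^{(i)}\in(0,1]$ such that $\cQ_{\mu^{(i)}}$ contains the closed $\mu^{(i)}$-neighborhood of $\sI([c_02^{-i}\cT,C_0]^2)$.

We divide the indices $j$ into consecutive blocks $i=1,2,\dots$. Block $i$ consists of $K_i$ cycles through $\mathbb D$, with
\[
h_j=\ell_iw_{\xi_j},\qquad \ell_i=2^{-i}\cT/K_i,\qquad \mu_j=\mu^{(i)}.
\]
Then $\sum_jh_j=\cT$. As \eqref{rec} runs downward through block $i$, $\fs_j$ increases from $2^{-i}\cT$ to $2^{1-i}\cT$.

The maps $\hat\sE_\xi$ are smooth on the compact convex set $\cQ_{\mu^{(i)}}$. So one step of \eqref{rec} moves the symbol by $O(\ell_i)$, and one cycle agrees with the time-$\ell_i$ flow of $\mathsf F$ up to $O(\ell_i^2)$. By the discrete Gr\"onwall inequality there are $L_i,C_i\ge1$, independent of $K_i$, with the following two properties.
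\begin{itemize}
\item Within block $i$, the distance between two trajectories in $\cQ_{\mu^{(i)}}$ grows by a factor of at most $L_i$.
\item If $|\sA_j-\bar\sA(\fs_j)|\le d$ at some index of block $i$, then this error is at most $L_i(d+C_i\ell_i)$ for the rest of the block, provided that this number is at most $\mu^{(i)}$.
\end{itemize}
Set
\[
d_0=\delta,\qquad d_i=2^{-i-1}L_i^{-1}\min\{d_{i-1},\mu^{(i)}\}.
\]
Take $K_i$ so large that $C_i\ell_i\le d_i$ and that $g_j\le g_0(\mu^{(i)})$ throughout block $i$.

The error vanishes at $j=J$. By downward induction it is at most $d_i$ on entering block $i$, and at most $2^{-i}\min\{d_{i-1},\mu^{(i)}\}$ throughout that block. This proves (a).

For (b), consider two admissible triples whose cutoffs lie beyond block $i$. On entering block $i$, their trajectories differ by at most $2d_i$ plus the difference of the two values of $\bar\sA(2^{-i}\cT)$. The latter tends to zero as both triples tend to $(\nu,\kappa,\infty)$. Hence, at any fixed index $j$ and for all large $i$, the upper limit of their distance is at most
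\[
2L_1\cdots L_id_i\le2^{1-i}\delta.
\]
Letting $i\to\infty$ proves (b). Finally, $|\sA_j^{\nu,\kappa}-\sI(\Phi_{\fs_j}(\nu,\kappa))|\le2^{-i}\delta$ for $j$ in block $i$, which gives (c).\qed

\end{document}
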